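\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\hh}{\hat h}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\End}{End}
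\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ind}{ind}

\title{Intersections at the Edge of the B\'ezout Range:\\ Heights, Transversality and Galois Orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
What can be said about a single point at which a subvariety $V$ of an abelian variety meets an algebraic subgroup of complementary dimension? Such points are plentiful, so the Zilber--Pink conjecture does not constrain them.

We prove that, over a number field and for any $V$ not contained in a proper coset, a generic sequence of such points behaves like the whole intersection cycles. The intersections are transversal, the degrees tend to infinity, and the heights are asymptotic to the values predicted by arithmetic intersection theory. Along a subsequence some non-zero quotient has bounded height, and on any such quotient the Galois orbits equidistribute at every place. No non-degeneracy is assumed, so the theorem covers the intersections $X\cap[n]Y$ studied by Baldi and Urbanik. As an application, all but finitely many higher Weierstrass points of a curve have weight one, their N\'eron--Tate heights converge, and their Galois orbits equidistribute.
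\end{abstract}

\tableofcontents

\section{Introduction}

Let $A\neq0$ be an abelian variety over a number field $K\subset\Qb\subset\C$, and let $\hh$ be the N\'eron--Tate height of a symmetric ample line bundle $L$. Subvarieties are closed and geometrically irreducible. This paper is about the following points.

\begin{defn}
Let $V\subset A$ be a subvariety of dimension $d$, defined over $K$. We say that $V$ \emph{generates} $A$ if it lies in no translate of a proper abelian subvariety. A sequence in $V(\Qb)$ is \emph{generic} if every proper closed subset of $V$ contains only finitely many of its terms. A \emph{typical sequence} on $V$ is a generic sequence $(x_i)$, together with abelian subvarieties $H_i\subset A$ of codimension $d$, such that
\[ x_i\in H_i+e_i\quad\text{for some } e_i\in A(\Qb)\text{ with }\hh(e_i)\to0 .\]
\end{defn}

\begin{rem}
The main case is the one where the $e_i$ are torsion. Then $x_i$ lies on an algebraic subgroup whose dimension is complementary to that of $V$.
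\end{rem}

\subsection{Motivations: the two sides of the B\'ezout range}

For subvarieties $X,Y$ of a simple abelian variety, Baldi and Urbanik \cite{BU} study $X\cap[n]Y$ by intersecting $Y\times X$ with the graph $\Gamma_n$ of $[n]$. Inside the B\'ezout range, where $\dim X+\dim Y\ge\dim A$, they show that the intersection has the expected dimension for all but finitely many $n$, and that these intersections together are analytically dense in $X$. Outside the range they show that it consists of torsion points for a set of $n$ of density one. The second result has since been superseded, for curves by Barroero, Dill and K\"uhne \cite{BDK}, and in general by the following theorem from a recent preprint.

\begin{thm}[OpenAI \cite{OAI}]\label{zp}
If $V$ lies in no proper algebraic subgroup of $A$, then its points on algebraic subgroups of codimension greater than $d$ are not Zariski dense in $V$.
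\end{thm}

A proof of the Zilber--Pink conjecture for mixed Shimura varieties has also been announced; see the introduction of \cite{SA}. These statements concern codimension greater than $d$. In codimension exactly $d$, the completed Zilber--Pink philosophy describes the intersection points collectively: they are dense, and the intersection cycles equidistribute (cf.\ \cite{BU,TT}). It leaves open whether an individual point can be multiple, or rational over $K$, or of unexpected height.

Two classical results address individual points. The first is the equidistribution theorem of Szpiro, Ullmo and Zhang \cite{SUZ}, which concerns typical sequences with $V=A$ and $H_i=0$. The second is the abelian form of the Bounded Height Conjecture, which goes back to Bombieri, Masser and Zannier \cite{BMZ}.

\begin{thm}[Habegger \cite{Ha}]\label{hab}
Suppose that $V$ is non-degenerate, meaning that $\dim\pi(V)=\min(d,\dim B)$ for every quotient $\pi:A\to B$. Then $\hh$ is bounded on the points of a dense open subset of $V$ that lie on algebraic subgroups of codimension $d$.
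\end{thm}

Neither result applies to $Y\times X$. This variety is degenerate, and the points $(y,ny)$ have unbounded height.

\subsection{Main results}

We prove one general theorem and then specialize it twice:
\begin{itemize}
\item[-] Theorem \ref{main} describes typical sequences on any $V$ that generates $A$;
\item[-] Theorem \ref{XY} treats the intersections $X\cap[n]Y$; and
\item[-] Theorem \ref{weier} treats the higher Weierstrass points of a curve.
\end{itemize}

\subsubsection{Intersections with algebraic subgroups}

Let $H$ be an abelian subvariety of codimension $d$ such that $V\to A/H$ is surjective. Let $\bar M_H$ be the pull-back to $A$ of a symmetric ample line bundle on $A/H$ with its canonical adelic metric. For an integrable adelic line bundle $\bar N$ on $A$ and a place $v$ of $K$, define the \emph{expected height} and the \emph{expected measure}
\[ h_{\bar N}(V\cdot H)=\frac{\bar M_H^d\cdot\bar N\cdot V}{M_H^d\cdot V},\qquad \mu_{H,v}=\frac{c_1(\bar M_H|_V)_v^d}{M_H^d\cdot V}. \]
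By Yuan's theorem \cite{Yu}, these are the limits of the heights and of the Galois orbits along a generic sequence in $V\cap(H+A_{\rm tors})$, when $H$ is \emph{fixed}. At an archimedean place, $\mu_{H,v}$ is the normalized restriction to $V$ of the invariant form Poincar\'e dual to $H$. We show that the same quantities govern each point when $H$ moves arbitrarily. Write $\delta_{x,v}$ for the uniform probability measure on the Galois orbit of $x$ at $v$.

\begin{thm}\label{main}
Suppose that $V$ generates $A$, and let $(x_i,H_i)$ be a typical sequence on $V$.
\begin{enumerate}
\item[(1)] For every $\delta$, only finitely many $x_i$ lie on a proper closed subset of $V$ that is defined over $K$ and has degree at most $\delta$. In particular $[K(x_i):K]\to\infty$.
\item[(2)] For all large $i$, the point $x_i$ is smooth on $V$, and $T_{x_i}V\oplus\Lie H_i=\Lie A$.
\item[(3)] For every quotient $\pi:A\to B$ and every integrable adelic line bundle $\bar N$ on $B$,
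\[ h_{\bar N}(\pi x_i)=h_{\pi^*\bar N}(V\cdot H_i)+o\bigl(1+\hh(\pi x_i)\bigr). \]
\item[(4)] There is a non-zero quotient $\pi:A\to B$ such that $\hh(\pi x_i)$ is bounded along a subsequence.
\item[(5)] If $\pi$ is a quotient over $K$ with $\hh(\pi x_i)$ bounded, then $\pi_*\delta_{x_i,v}-\pi_*\mu_{H_i,v}\to0$ weakly at every place $v$.
\end{enumerate}
\end{thm}

\begin{cor}\label{open}
Suppose that $V$ generates $A$. There are a dense open set $U\subset V$, non-zero quotients $\pi_1,\dots,\pi_k$ of $A$ and a constant $c$ with the following property. Every algebraic subgroup $G$ of codimension $d$ meets $U$ transversally, and $\min_l\hh(\pi_lx)\le c$ for all $x\in (U\cap G)(\Qb)$.
\end{cor}

So on $U$ all these subgroups are transversal simultaneously, as general translates are in Kleiman's theorem. The corollary also gives a bounded height theorem with no non-degeneracy hypothesis. For non-degenerate $V$, Theorem \ref{main} can be deduced from the results of \cite{Ha,Yu}; its content lies in the degenerate case.

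\subsubsection{The intersections $X\cap[n]Y$}

Let $\eta_X$ denote the invariant form on $A(\C)$ that is Poincar\'e dual to $X$.

\begin{thm}\label{XY}
Let $X,Y\subset A$ be subvarieties over $K$, each generating $A$, with $\dim X+\dim Y=\dim A$.
\begin{enumerate}
\item[(1)] Let $(y_i)$ be a generic sequence in $Y$ with $n_iy_i\in X$, where the $n_i$ are integers and $|n_i|\to\infty$. Then $Y$ and $[n_i]^{-1}X$ meet transversally at $y_i$ for large $i$, and $[K(y_i):K]\to\infty$. The heights $\hh(y_i)$ converge, and the Galois orbits of the $y_i$ equidistribute at every place. The limits depend only on $X$, $Y$ and $L$. At an archimedean place the limit measure is $\eta_X|_Y/(X\cdot Y)$.
\item[(2)] Suppose that $A$ is simple. Then the genericity in (1) is automatic if the $y_i$ are not torsion. Moreover, for all but finitely many $\lambda\in\End(A)$, the graph of $\lambda$ meets $Y\times X$ transversally at every non-torsion point of intersection.
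\end{enumerate}
\end{thm}

Thus for simple $A$ and large $n$, \emph{every} non-torsion point of $Y\cap[n]^{-1}X$ has almost the same height, and its Galois orbit alone is almost equidistributed in $Y$.

\subsubsection{Weierstrass points}

Let $C/K$ be a smooth projective curve of genus $g\ge2$. For $m\ge2$ put $r=h^0(mK_C)=(2m-1)(g-1)$. A point $y$ is a \emph{Weierstrass point of order $m$} if the vanishing orders of $H^0(mK_C)$ at $y$ are not $0,\dots,r-1$. It has \emph{weight one} if they are $0,\dots,r-2,r$. Fix a divisor class $\xi$ with $(2g-2)\xi=K_C$, and let $\Theta=W_{g-1}-(g-1)\xi$ be the corresponding symmetric theta divisor on the Jacobian. Let $\omega_a^2$ be Zhang's admissible self-intersection \cite{Z93}, divided by $[K:\Q]$.

\begin{thm}\label{weier}
Let $y_i\in C(\Qb)$ be distinct Weierstrass points of orders $m_i\ge2$. Then $y_i$ has weight one in order $m_i$ for all large $i$, and
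\[ [K(y_i):K]\to\infty,\qquad \hh_\Theta(y_i-\xi)\to\frac{\omega_a^2}{4g-4}. \]
The Galois orbits of the $y_i$ equidistribute to the Arakelov measure at the archimedean places and to Zhang's admissible measure at the finite places.
\end{thm}

For the full Weierstrass divisors, equidistribution is due to Neeman \cite{Ne} over $\C$ and to Amini \cite{Am} in a non-archimedean setting, and the average height was studied by Burnol \cite{Bu}. Theorem \ref{weier} concerns single Galois orbits.

\subsubsection{Earlier work and method}

Tangential intersections with subgroups have been treated for curves by March\'e and Maurin \cite{MM}, Ottolini \cite{Ot}, and Ballini, Capuano and Ottolini \cite{BCO}. A toric height bound in the spirit of Theorem \ref{main}(4), for one-parameter families, is due to Amoroso, Masser and Zannier \cite{AMZ}.

The closest work in method is \cite{OAI}, together with \cite{BDK} for products of two curves. Four ingredients of our proof appear in \cite{OAI}: separating a point into height scales, copying the lower coordinates into the higher factors, comparing two measures in the manner of Ullmo and Zhang \cite{Ul,Z98}, and using the product theorem with bounded fields of definition. Behind these stands the method of Vojta and Faltings \cite{Vo,Fa}, as developed by R\'emond and Dill \cite{Re,Di}. We do not use the results of \cite{OAI} or \cite{BDK}.

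In those papers the method leads to a contradiction. Our points exist, and three further steps are needed. We perturb the height inequality in both directions, which turns it into an asymptotic formula (Proposition \ref{formula}). We analyse the case of equality in the dimension count (Proposition \ref{rigid}). Finally, we identify the limit by comparing $x_i$ with a much more generic point on a torsion translate of $H_i$ (\S\ref{proofmain}).

\begin{rem}
We obtain no rates of convergence, and we do not prove that the intersections are irreducible over $K$. The hypothesis on $V$ is needed for (1): take the points $(iP,P)$ on $E\times\{P\}$, where $E$ is an elliptic curve and $P$ is not torsion.

The boundedness in (5) is needed too. Take $V=E\times C$, where the curve $C$ generates $E^2$, and $x_i=(n_ia_i,a_i,\tau_i)$ with $\tau_i$ torsion and $a_i$ not. By Dirichlet's theorem one can choose $n_i$ so that the sequence is generic and all conjugates of $n_ia_i$ tend to $0$. The first projection of $\mu_{H_i,v}$ is nevertheless the Haar measure.
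\end{rem}

\subsection{Plan of the paper}

Section \ref{back} collects the results we quote and sets up a language for sequences. Section \ref{geom} contains the geometry, and Section \ref{heights} the height inequality and its consequences. Theorem \ref{main} is proved in Section \ref{typical}, and the two applications in Section \ref{appl}.

\section{General background}\label{back}

\subsection{Adelic line bundles and the product theorem}

We use adelic line bundles \cite{Z95,YZ} with rational coefficients, written additively. \emph{Nef} means a uniform limit of nef models, and \emph{integrable} means a difference of nef bundles. Intersection numbers of nef bundles are non-negative. Heights and arithmetic intersection numbers are absolute, and sums over the places of a number field carry the usual weights.

We write $\one$ for the trivial bundle, metrized at the archimedean places so that every point has height $1$. A smooth or model function $f$ at one place defines an integrable bundle $\mathcal O(f)$, and such functions are dense among the continuous ones. Let $W$ be a projective variety of dimension $D$ over a number field $K'$. We call $\bar N$ \emph{effective} on $W$ if some multiple has a non-zero section over $K'$ of norm at most $1$ at all places.

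\begin{thm}\label{YZ}
Let $\bar P$ and $\bar Q$ be nef on $W$.
\begin{enumerate}
\item[(1)] {\rm(\cite[Thm.~2.2]{Yu}, \cite[Thm.~5.2.2]{YZ})} If $\bar P^{D+1}>(D+1)\bar P^D\cdot\bar Q$, then $\bar P-\bar Q$ is effective.
\item[(2)] {\rm(\cite[Thm.~1.10]{Z95})} If $P$ is ample, the essential minimum of $h_{\bar P}$ on $W$ is at most $\bar P^{D+1}/P^D$.
\end{enumerate}
\end{thm}

The height $h(W)$ of a projective subvariety is the Weil height of its Chow point. The \emph{index} at a point of a form of multidegree $(\delta_j)$ on $\prod\PP^{d_j}$ is the least value of $\sum|\alpha_j|/\delta_j$ over the derivatives $\partial^\alpha$ that do not vanish there. We use Faltings' product theorem \cite{Fa} in the form given by Evertse \cite[Thms.~1, 2 and Corollary]{Ev}.

\begin{thm}\label{product}
Given $d_1,\dots,d_s\ge1$ and $\kappa>0$, there is a constant $c$ with the following property. Let $P\ne0$ be a form on $\prod\PP^{d_j}$ over a number field $K'$, of multidegree $(\delta_j)$ with $\delta_{j+1}\ge c\delta_j$. Suppose that $P$ has index at least $\kappa$ at an algebraic point $(u_j)$. Then some $u_j$ lies on a subvariety $Z\subsetneq\PP^{d_j}$ of degree at most $c$, defined over an extension of $K'$ of degree at most $c$, with
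\[ \delta_j\,h(Z)\le c\,(\delta_1+\dots+\delta_s+h(P)). \]
\end{thm}
\noindent (The case $s=1$ follows by adding a factor $\PP^1$ and a point of large degree on it.)

\subsection{Real homomorphisms}

Every abelian variety below carries a symmetric very ample line bundle with its canonical metric, denoted $\bar L$. The finite-dimensional space $\Hom(A,A')_\R$ acts on Lie algebras and on $A(\Qb)\otimes\R$. For any norm on it there is a constant $c$ with $\hh(\psi a)\le c\|\psi\|^2\hh(a)$. For rational $\psi$ the bundle $\psi^*\bar L$ is nef and depends quadratically on $\psi$, and $R\bar L-\psi^*\bar L$ is nef for $R>c\|\psi\|^2$.

The algebra $\End(A')_\R$ is stable under the Rosati involution. It therefore contains the orthogonal projector onto the image of any real homomorphism $\psi$ into $A'$, since this projector is a polynomial in $\psi\psi^*$.

\subsection{Sequences as points}

Fix a non-principal ultrafilter on $\mathbb N$. Objects depending on $i$ are called \emph{varying}, and we drop the index. All other objects are \emph{fixed}. Assertions about varying objects are meant for a set of $i$ in the ultrafilter, and $\lim$, $O$, $o$, $\asymp$ are taken along it. An assertion that holds for every ultrafilter holds for all large $i$.

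Let $\Omega$ be the ultrapower of $\Qb$. A varying algebraic point of a fixed variety is an $\Omega$-point. A \emph{varying subvariety} always has bounded degree, and so is the same thing as a subvariety over $\Omega$. The following subfields of $\Omega$ are algebraically closed:
\begin{gather*}
F=\{a:[\Q(a):\Q]=O(1)\},\\
\Omega_{O(\lambda)}=\{a:h(a)=O(\lambda)\}\quad(\lambda\ge1),\qquad
\Omega_{o(\lambda)}=\{a:h(a)=o(\lambda)\}\quad(\lambda\to\infty).
\end{gather*}
A varying subvariety $W$ is defined over $\Omega_{O(\lambda)}$ exactly when $h(W)=O(\lambda)$, and similarly for $o(\lambda)$. The standard comparison of Chow heights with intersection numbers \cite{BGS} gives, for any fixed nef $\bar\Lambda$,
\begin{equation}\label{chow}
\bar\Lambda^{\dim W+1}\cdot W=O(1+h(W)).
\end{equation}

For an algebraically closed subfield $k\subset\Omega$, the \emph{$k$-locus} of a point $z\in A(\Omega)$ is the smallest subvariety over $k$ containing $z$. Homomorphisms map loci onto loci. A generic sequence in $V$ has $\Qb$-locus $V$.

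\begin{lem}\label{locus}
The $F$-locus $W$ of $z\in A(\Omega)$ has height $O(1+\hh(z))$. If $\hh(z)$ is bounded, then $W$ is the $\Qb$-locus of $z$.
\end{lem}

\begin{proof}
The variety $W$ is defined over a field $K'$ of bounded degree, and is cut out by forms of some fixed degree $\delta$. A varying form of degree $\delta$ over $K'$ is a form over $F$, so it vanishes at $z$ only if it vanishes on $W$. Hence the forms of degree $\delta$ vanishing on $W$ are those vanishing at all $K'$-conjugates of $z$. This space is defined by boundedly many linear equations of height $O(1+\hh(z))$. The last claim follows from Northcott's theorem, which says that $F\cap\Omega_{O(1)}=\Qb$.
\end{proof}

\section{Products of subvarieties}\label{geom}

Let $\bA=A_1\times\dots\times A_s$ be a product of complex abelian varieties, let $\bW=\prod W_j$ be a product of subvarieties, and let $\Psi$ be a linear map on $\Lie\bA$. We view tangent spaces as subspaces of $\Lie\bA$. Write $\rk_\bW\Psi$ for the rank of $\Psi$ on a general tangent space of $\bW$. We call $\Psi$ \emph{immersive} on $\bW$ if this rank is $\dim\bW$.

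Let $\omega$ be an invariant K\"ahler form on $\bA$, and let $\omega_\Psi$ be the pull-back under $\Psi$ of a positive hermitian form. Then $\rk_\bW\Psi\ge k$ if and only if $\int_\bW\omega_\Psi^k\wedge\omega^{\dim\bW-k}>0$. So \emph{generic ranks depend only on the cohomology classes of the $W_j$}.

\begin{lem}\label{family}
Let the $A_j$ be defined over $\Qb$. Let $z_j\in A_j(\Omega)$ have $\Qb$-locus $V_j$, and let $W_j\subset V_j$ be a varying subvariety containing $z_j$. Then $\bW$ belongs to a fixed irreducible family of products $\bW'\subset\bV=\prod V_j$, whose members have the same cohomology classes and cover a dense subset of $\bV$.
\end{lem}

\begin{proof}
The variety $W_j$ is defined over a finitely generated extension of $\Qb$. Spread it out to a flat family with integral fibres over a fixed irreducible base. The total space dominates $V_j$, because its image contains $z_j$. Now take the product of these families.
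\end{proof}

It follows that a general point $v\in\bV$ is a smooth point of some member $\bW'$, and that finitely many given linear maps may be assumed to have their generic ranks on $T_v\bW'$. In particular, a map that is immersive on $\bV$ is immersive on $\bW$.

A \emph{product subgroup} is a product $C=\prod C_j$ of abelian subvarieties $C_j\subset A_j$. We write $\fc=\Lie C$, we write $\bW_C$ for the image of $\bW$ in $\bA/C$, and we write $\Psi_C$ for the map on $\Lie(\bA/C)$ obtained by reducing $\Psi$ modulo $\Psi(\fc)$. We say that $C$ is \emph{adapted} to $(\bW,\Psi)$ if, for a general tangent space $T$ of $\bW$,
\[ \text{(a)}\quad T\cap\ker\Psi\subset\fc,\qquad\qquad\text{(b)}\quad\Psi(T\cap\fc)=\Psi(\fc). \]
The next argument is modelled on the proofs of Barth's theorem by Prasad \cite{Pr} and Debarre \cite{De}.

\begin{lem}\label{adapted}
Adapted product subgroups exist. If $C$ is adapted, then $\Psi_C$ is immersive on $\bW_C$.
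\end{lem}

\begin{proof}
Let $\bW^\circ$ be the open set of smooth points where $\Psi$ has its generic rank. There $\Psi\circ\log$ is locally a holomorphic map of constant rank. Let $S_w$ be a small connected piece of its fibre through $w$. Let $Z_j(w)$ be the Zariski closure of the projection of $S_w$ to $A_j$, and let $C_j(w)$ be the abelian subvariety generated by $Z_j(w)-Z_j(w)$. There are only countably many abelian subvarieties, so $C=\prod C_j(w)$ is constant on a Zariski dense set $\Sigma\subset\bW^\circ$. For $w\in\Sigma$ we have $T_w\bW\cap\ker\Psi=T_wS_w\subset\fc$. This condition is closed, so (a) holds on all of $\bW^\circ$.

Let $W_j^\circ$ be the open set of smooth points $u$ at which $T_uW_j\cap\Lie C_j$ has the least dimension. Take $w\in\Sigma\cap\prod W_j^\circ$. Near $w$, the fibre of $\bW\to\bA/C$ through $w$ is a manifold containing $S_w$, with tangent spaces $T_{w'}\bW\cap\fc$. By (a), $\Psi\circ\log$ has constant rank on this manifold. The constant rank theorem shows that $E=\Psi(T_{w'}\bW\cap\fc)$ is independent of $w'\in S_w$. So the inclusion
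\[ \Psi(T_uW_j\cap\Lie C_j)\subset E \]
holds for $u$ in the projection of $S_w$. It is a Zariski closed condition on $W_j^\circ$, so it holds on $Z_j(w)\cap W_j^\circ$. In particular $\Psi(T_uZ_j(w))\subset E$ for general $u\in Z_j(w)$. These tangent spaces span $\Lie C_j$, by generic smoothness of the surjection onto $C_j$ from a product of copies of $Z_j(w)$. Hence $\Psi(\fc)\subset E$. This proves (b) on a Zariski dense set, and so in general.

Finally, let $C$ be any adapted subgroup, and let $v\in T$ satisfy $\Psi(v)\in\Psi(\fc)$. By (b) we have $v\in(T\cap\ker\Psi)+\fc$, and by (a) this equals $\fc$.
\end{proof}

\begin{lem}\label{difference}
There are a product subgroup $C$ and an integer $m\ge2$ such that:
\begin{enumerate}
\item[(i)] $\Psi(\fc)\subset\Psi(T)$ for a general tangent space $T$ of $\bW$;
\item[(ii)] $\Psi_C$ is immersive on $\bW_C$;
\item[(iii)] the map $(v_1,\dots,v_m)\mapsto(\Psi_C(v_k-v_1))_{2\le k\le m}$ is immersive on $\bW_C^m$.
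\end{enumerate}
\end{lem}

\begin{proof}
Put $U=\bigcap_{w\in\bW^\circ}\Psi(T_w\bW)$. For large $m$, this is already the intersection over $m$ general points. Let $C$ be adapted to $\Psi$ modulo $U$. By (b) we have $\Psi(\fc)\subset\Psi(T_w\bW)$ for general $w$, hence for all $w\in\bW^\circ$, and so $\Psi(\fc)\subset U$. By (a) we have $U\subset\Psi(\fc)$. Thus $U=\Psi(\fc)$, which gives (i), and Lemma \ref{adapted} gives (ii). If the vectors $\Psi_C(v_k)$ at $m$ general points are all equal, they lie in $U/U=0$. So (iii) follows from (ii).
\end{proof}

Conditions (a), (b) and (i)--(iii) can all be written as equalities between generic ranks. If they hold for one member of a family as in Lemma \ref{family}, they therefore hold for all members.

\section{Heights at several scales}\label{heights}

Fix abelian varieties $A_1,\dots,A_s$ over $\Qb$. A \emph{scale} is a tuple $\bn$ of varying positive integers with $n_{j+1}=o(n_j)$. Put
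\[ \Delta=\mathrm{diag}(1/n_1,\dots,1/n_s)\in\End(\bA)_\Q,\qquad \bar L_\bn=\sum_jn_j^{-2}\bar L_j . \]
A point $\bz=(z_j)\in\bA(\Omega)$ \emph{has scale $\bn$} if $\hh(z_j)=O(n_j^2)$ for all $j$. A fixed real homomorphism $\Psi$ on $\bA$ is \emph{null} for $\bz$ if $\hh(\Psi\Delta\bz)\to0$. If $C$ is a product subgroup, we realize $\Psi_C$ as a real homomorphism by composing $\Psi$ with the orthogonal projector whose kernel is $\Psi(\fc)$. If $\Psi$ is null for $\bz$, then $\Psi_C$ is null for the image of $\bz$.

A varying adelic line bundle $\bar N$ on $\bA$ is \emph{admissible} if two conditions hold. It is a linear combination of finitely many fixed adelic line bundles with bounded rational coefficients. Moreover $RL_\bn-N$ is ample for some fixed integer $R$. Admissible bundles include all bounded combinations of the following: $\one$; the bundles $(\psi\Delta)^*\bar L$ with $\psi$ rational and bounded; and the bundles $n_j^{-2}\bar N_0$ with $\bar N_0$ fixed on $A_j$.

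\subsection{The height inequality}

A small section bounds the height from below away from its zeros. The next proposition says that $\bz$ obeys this bound even when it lies among those zeros.

\begin{prop}\label{key}
Let $\bz$ have scale $\bn$, let $W_j$ be the $k_j$-locus of $z_j$, and let $\bar N$ be admissible. Assume one of the following:
\begin{enumerate}
\item[(I)] $k_j=F$ for all $j$;
\item[(II)] $n_s\to\infty$, $k_j=\Omega_{o(n_j^2)}$ for all $j$, and $\bar N=\bar N_0+\delta\one$, where $\bar N_0$ is symmetric with its canonical metric and $\delta\to0$.
\end{enumerate}
If $\bar N$ is effective on $\bW$, then $\lim h_{\bar N}(\bz)\ge0$. In case (I), effectivity is understood over a field of bounded degree.
\end{prop}

\begin{proof}
Let $\sigma\neq0$ be a section of $kN$ on $\bW$, defined over $K'$ and of norm at most $1$. We may replace it by a power, so $k$ is as large and divisible as we wish. In both cases $h(W_j)=O(n_j^2)$, using Lemma \ref{locus} in case (I).

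Put $d_j=\dim W_j$ and embed $A_j$ by $L_j$. After a fixed linear change of coordinates, $X_0(z_j)\ne0$ and the first $d_j+1$ coordinates define a finite map $u_j:W_j\to\PP^{d_j}$. The point $u_j(z_j)$ is generic over $k_j$, so $u_j$ is \'etale above it. Thus the functions $X_a/X_0$ with $1\le a\le d_j$, centred at $z_j$, form a system $t_j$ of local coordinates. Define
\[ \ind\sigma=\min\Bigl\{k^{-1}\sum_j|\alpha_j|\,n_j^2\ :\ \partial_t^\alpha\sigma(\bz)\ne0\Bigr\}. \]

\emph{Step 1: $\ind\sigma\to0$.} Choose a section $\tau$ of $k(RL_\bn-N)$ on $\bA$, defined over a fixed number field, with $\tau(\bz)\ne0$. In case (II) we may also arrange that $\sum_v\log\|\tau\|_{v,\sup}\le o(k)$ for the canonical metric. Indeed, start with a basis of sections of a very ample multiple and pull it back by $[l]$, for $l$ large. This preserves the sup norms, multiplies the bundle by $l^2$, and one of the pull-backs is non-zero at $\bz$.

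The map $u=\prod u_j$ is finite of bounded degree $e$. Let $P$ be the norm of $\sigma\tau$ along $u$. It is a non-zero form on $\prod\PP^{d_j}$ of multidegree $\delta_j=ekR/n_j^2$; factors with $d_j=0$ are omitted. Near $u(\bz)$ it is the product of $e$ regular branches, one of which is $\sigma\tau$ near $\bz$. Its index at $u(\bz)$ is therefore at least $(\ind\sigma)/(eR)$.

Suppose that $\ind\sigma$ does not tend to $0$. Since $\delta_{j+1}/\delta_j\to\infty$, Theorem \ref{product} gives an index $j$ and a varying subvariety $Z\subsetneq\PP^{d_j}$ containing $u_j(z_j)$. It suffices to show that $Z$ is defined over $k_j$, because this contradicts the genericity of $u_j(z_j)$. In case (I) this is part of Theorem \ref{product}.

In case (II), each coordinate on $W_j$ satisfies a monic homogeneous equation over $k_j[X_0,\dots,X_{d_j}]$, whose coefficients have height $o(n_j^2)$. Hence the canonical metric on $L_j|_{W_j}$ and the pull-back by $u_j$ of the standard metric differ by factors whose logarithms sum over all places to $o(n_j^2)$. It follows that
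\[ h(P)\le e\bigl(k\delta+o(k)\bigr)+\sum_j\delta_j\cdot o(n_j^2)=o(k). \]
Also $\sum_j\delta_j=o(k)$, because $n_s\to\infty$. Theorem \ref{product} now gives $h(Z)=o(n_j^2)$, as required.

\emph{Step 2: local estimates.} Fix $\eta>0$. There are fixed numbers $\rho_v\in(0,1]$ and $\eta_v\ge0$, with $\rho_v=1$ and $\eta_v=0$ for almost all $v$ and with $\sum_v\eta_v\le\eta$, that have the following property. On every open ball of radius $\rho_v$ in $\bA(\C_v)$, for the projective distance, each of the fixed bundles occurring in $\bar N$ has an analytic frame whose logarithmic norm varies by at most $\eta_v$. At almost all places this holds because the metrics come from one model. At the others it follows from uniform continuity. Consequently $kN$ has frames with variation at most $c_1k\eta_v$, where $c_1$ is fixed and independent of $\eta$.

Let $y$ be an affine coordinate on $W_j$, centred at $z_j$. It satisfies an irreducible equation in $(t_j,y)$ of bounded degree. By genericity, the $y$-derivative of this equation is non-zero at $z_j$. Dividing by that value gives
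\[ y=\sum_{(\alpha,b)\ne(0,0),(0,1)}q_{\alpha b}\,t_j^\alpha y^b,\qquad h(q_{\alpha b})=O(n_j^2). \]
For a place $w\mid v$ of a field containing all the data, let $\Lambda_{j,w}$ be the maximum of $1$ and all the $|q_{\alpha b}|_w$, over all coordinates $y$. At archimedean $w$, multiply it by a large fixed constant. Put $r_{j,w}=\rho_v\Lambda_{j,w}^{-2}$. For $|t_j|_w<r_{j,w}$, iterating the right-hand side from $y=0$ converges to an analytic solution with $|y|_w<\rho_v/\Lambda_{j,w}$. So the polydisc of radii $(r_{j,w})_j$ parametrizes a neighbourhood of $\bz$ in $\bW$ that lies in a ball of radius $\rho_v$. Moreover
\[ \sum_w\log(1/r_{j,w})\le c_2(\eta)\,n_j^2 \]
for a fixed constant $c_2(\eta)$.

\emph{Step 3: conclusion.} Let $\alpha$ realize $\ind\sigma$. All smaller derivatives of $\sigma$ vanish at $\bz$. Hence $\zeta=\partial_t^\alpha\sigma(\bz)/\alpha!$ is a non-zero algebraic element of the fibre of $kN$ at $\bz$, and it does not depend on the frame used to compute it. Cauchy's inequality in the frames of Step 2 gives
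\[ \log\|\zeta\|_w\le c_1k\eta_v+\sum_j|\alpha_j|\log(1/r_{j,w}). \]
Summing over $w$ and dividing by $k$, we get $-h_{\bar N}(\bz)\le c_1\eta+c_2(\eta)\ind\sigma$. By Step 1, $\lim h_{\bar N}(\bz)\ge-c_1\eta$, and $\eta$ was arbitrary.
\end{proof}

\subsection{An asymptotic formula}\label{asymp}

Let $\bW=\prod W_j$ be any varying product with $h(W_j)=O(n_j^2)$. Put $d_j=\dim W_j$, $D=\sum d_j$ and $\nu=\prod n_j^{-2d_j}$. Let $\Psi$ be a fixed real homomorphism that is immersive on $\bW$. Choose a varying rational homomorphism $\tilde\Psi\to\Psi$, and put
\[ \bar M=(\tilde\Psi\Delta)^*\bar L . \]
This bundle is nef and admissible. If $\bz$ has scale $\bn$ and $\Psi$ is null for $\bz$, then $h_{\bar M}(\bz)\to0$.

The map $\Delta$ preserves each tangent space of $\bW$ and acts on it with determinant $\nu^{1/2}$. Hence on $\bW(\C)$ we have
\begin{equation}\label{scaling}
c_1(\bar M)^D=\nu\,c_1(\tilde\Psi^*\bar L)^D .
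\end{equation}
Only finitely many cohomology classes have bounded degree, so the classes of the $W_j$ are fixed. Thus $M^D/\nu$ has a positive limit. Here and below, intersection numbers are taken on $\bW$.

Let $\bar\Lambda_j$ be fixed nef bundles on the $A_j$. By \eqref{chow} we have $(\sum_jn_j^{-2}\bar\Lambda_j)^{D+1}=O(\nu)$. Since $R\bar L_\bn-\bar M$ is nef for some fixed $R$, every intersection number among $\bar M$, $\one$ and the $n_j^{-2}\bar\Lambda_j$ is $O(\nu)$. So for $\bar N=n_j^{-2}\bar N_0$, with $\bar N_0$ fixed and integrable on $A_j$, the limit
\[ I(\bar N)=\lim\frac{\bar M^D\cdot\bar N}{M^D} \]
is finite.

\begin{lem}\label{effective}
Let $c<I(\bar N)$ be rational. For every sufficiently small fixed rational $\ep>0$, the bundle $\bar M+\ep(\bar N-c\one)$ is effective on $\bW$.
\end{lem}

\begin{proof}
Write $\bar N-c\one=\bar N'-\bar N''$, where $\bar N'$ and $\bar N''$ are nef combinations of the bundles just listed. For $\bar P=\bar M+\ep\bar N'$ and $\bar Q=\ep\bar N''$ we have
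\[ \bar P^{D+1}-(D+1)\bar P^D\cdot\bar Q=\bar M^{D+1}+(D+1)\ep\bigl(\bar M^D\cdot\bar N-cM^D\bigr)+O(\ep^2\nu), \]
with a constant independent of $\ep\le1$. As $\bar M^{D+1}\ge0$, this is positive for small $\ep$. Apply Theorem \ref{YZ}(1).
\end{proof}

\begin{prop}\label{formula}
Let $\bz$ have scale $\bn$, let $W_j$ be the $F$-locus of $z_j$, and let $\Psi$ be null for $\bz$ and immersive on $\bW$. Then for every fixed integrable $\bar N_0$ on $A_j$,
\[ \lim n_j^{-2}h_{\bar N_0}(z_j)=I(n_j^{-2}\bar N_0). \]
Moreover the essential minimum of $h_{\bar M}$ on $\bW$ tends to $0$.
\end{prop}

\begin{proof}
Put $\bar N=n_j^{-2}\bar N_0$. Lemma \ref{effective}, Proposition \ref{key}(I) and $h_{\bar M}(\bz)\to0$ give $\lim h_{\bar N}(\bz)\ge c$ for every rational $c<I(\bar N)$. The same argument for $-\bar N$ gives the opposite inequality.

If $\bar M^{D+1}/M^D$ did not tend to $0$, then $\bar M-c\one$ would be effective for some fixed $c>0$, by Theorem \ref{YZ}(1). This would give $\lim h_{\bar M}(\bz)\ge c$, which is false. Now apply Theorem \ref{YZ}(2) to $\bar M+\ep\bar L_\bn$ and let $\ep\to0$ for each $i$. The essential minimum of $h_{\bar M}$ is then at most $\bar M^{D+1}/M^D$.
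\end{proof}

\subsection{Unbounded and bounded scales}

The next statement is a form of the generalized Vojta inequality (cf.\ \cite{Re,Di}).

\begin{prop}\label{high}
Suppose that $n_s\to\infty$. Let $\bz$ have scale $\bn$, and let $V_j$ be the $\Qb$-locus of $z_j$. If some $\Psi$ is null for $\bz$ and immersive on $\bV$, then $\hh(z_j)=o(n_j^2)$ for all $j$.
\end{prop}

\begin{proof}
Let $W_j$ be the locus of $z_j$ over $\Omega_{o(n_j^2)}$. By Lemma \ref{family}, $\Psi$ is immersive on $\bW$. By \eqref{chow} we have $\bar L_\bn^{D+1}=o(\nu)$, so every arithmetic intersection number of $\bar M$ and $\bar L_\bn$ is $o(\nu)$. Fix a rational $\ep>0$ such that $(M^D-D\ep M^{D-1}L_\bn)/\nu$ has a positive limit. For $\bar P=\bar M+\delta\one$ and $\bar Q=\ep\bar L_\bn$ we find
\[ \bar P^{D+1}-(D+1)\bar P^D\cdot\bar Q=(D+1)\,\delta\,(M^D-D\ep M^{D-1}L_\bn)+o(\nu), \]
where the last term does not depend on $\delta$. This is positive for a suitable varying rational $\delta\to0$. Then $\bar M-\ep\bar L_\bn+\delta\one$ is effective, and Proposition \ref{key}(II) gives $\ep\lim h_{\bar L_\bn}(\bz)\le\lim h_{\bar M}(\bz)=0$.
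\end{proof}

\begin{prop}\label{low}
Suppose that $n_s=1$. Let $\bz$ have scale $\bn$, let $W_j$ be the $F$-locus of $z_j$, and assume that $W_s$ generates $A_s$. If $\Psi$ is null for $\bz$, then $\Psi(\Lie A_s)\subset\Psi(T)$ for a general tangent space $T$ of $\bW$.
\end{prop}

\begin{proof}
By Lemma \ref{locus}, $W_s$ is fixed. Take $C$ and $m$ from Lemma \ref{difference}. By (i) it suffices to prove that $C_s=A_s$. Since $W_s$ generates $A_s$, this holds if the image $Y$ of $W_s$ in $A_s/C_s$ is a point. Replace $\bA,\bz,\bW,\Psi$ by their quotients modulo $C$, and suppose that $\dim Y>0$.

Regard $\bW^m$ as the product of the $W_j^m$, with the same scale $\bn$. By (ii) and (iii), both maps
\[ \Psi_1(v_1,\dots,v_m)=(\Psi v_k)_{k},\qquad \Psi_2(v_1,\dots,v_m)=(\Psi(v_k-v_1))_{k\ge2} \]
are immersive on it. Let $\bar M_1,\bar M_2$ and $I_1,I_2$ be the associated bundles and limits of \S\ref{asymp}, built from one approximation $\tilde\Psi$. By Proposition \ref{formula}, $\bW$ has a Zariski dense set of points of $\bar M$-height $o(1)$. Taking $m$-tuples of such points shows that the essential minimum of $h_{\bar M_1+\bar M_2}$ on $\bW^m$ tends to $0$.

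Enlarge $K$ so that our embedding defines a complex place, and so that the abelian varieties, the homomorphisms between them and the family of Lemma \ref{family} are defined over $K$. Let $f$ be a smooth function on $A_s^m(\C)$, placed at that place. We claim that $I_1(\mathcal O(f))=I_2(\mathcal O(f))$. If not, after changing the sign of $f$ we can choose rational numbers $c_1<I_1(\mathcal O(f))$ and $c_2<I_2(\mathcal O(-f))$ with $c_1+c_2>0$. Apply Lemma \ref{effective} twice with the same $\ep$, and multiply the two sections. Then $\bar M_1+\bar M_2-\ep(c_1+c_2)\one$ is effective. This contradicts the bound on the essential minimum, and the claim follows.

Up to the weight of the place, $I_l(\mathcal O(f))$ is the limit of the integral of $f$ against the normalized measure $c_1(\bar M_l)^{mD}$, averaged over the conjugates of $\bW^m$. All these conjugates have the same cohomology classes. By \eqref{scaling} and Fubini's theorem, the limit is $\int_{Y^m}f\,\theta_l$. Here $\theta_l$ is the smooth form obtained by integrating the invariant form $c_1(\Psi_l^*\bar L)^{mD}$ over $\prod_{j<s}W_j^m$ and normalizing. The claim therefore gives $\theta_1=\theta_2$ on the smooth locus of $Y^m$.

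Now $\theta_1$ is the $m$-fold exterior product of a non-zero form on $Y$, so it is non-zero at $(y,\dots,y)$ for some smooth point $y$. On the other hand, take a non-zero $v\in T_yY$. The vector $(v,\dots,v)$ is tangent to $\bW^m$ at every smooth point above $(y,\dots,y)$, and it is killed by $\Psi_2$. Hence $\theta_2$ vanishes at $(y,\dots,y)$. This is a contradiction.
\end{proof}

\section{Typical intersections}\label{typical}

Enlarging $K$ is harmless for Theorem \ref{main}, so we assume that all abelian subvarieties of $A$ are defined over $K$. Let $x\in A(\Omega)$ have $\Qb$-locus $V$ of dimension $d$, and suppose that $V$ generates $A$. Let $H$ be an abelian subvariety of codimension $r$ that depends on $i$, with no bound on its degree. Assume that $x\in H+e$ with $\hh(e)\to0$.

\subsection{The scale of a point}

For fixed abelian subvarieties $G,G'$, the height of $x$ modulo $(G\cap G')^0$ is comparable to the sum of its heights modulo $G$ and modulo $G'$. We use this to define a filtration, starting with $G_0=0$.

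Given $G_{j-1}$, let $z_j$ be the image of $x$ in $A_j=A/G_{j-1}$. If $\hh(z_j)$ is bounded, we stop and put $s=j$, $n_s=1$ and $G_s=A$. Otherwise we choose an integer $n_j$ with $n_j^2\asymp\hh(z_j)$. We then let $G_j\supsetneq G_{j-1}$ be the smallest fixed abelian subvariety containing $G_{j-1}$ modulo which $x$ has height $o(n_j^2)$.

The process terminates, possibly with $A_s=0$. It produces a scale $\bn$ and a point $\bz=(z_j)$ of that scale in $\bA=\prod A_j$. By construction, for $j<s$:
\begin{equation}\label{minimal}
\text{a fixed homomorphism $\pi$ on $A_j$ with $\hh(\pi z_j)=o(n_j^2)$ factors through $A_{j+1}$.}
\end{equation}

Let $V_j\subset A_j$ be the image of $V$, and let $\rho_j:A_j\to A_{j+1}$ be the projection, with $A_{s+1}=0$. Put $\fb_j=\Lie\ker\rho_j$ and $\fb=\bigoplus_j\fb_j$. Note that $\fb_s=\Lie A_s$.

Let $p_j\in\End(A)_\Q$ be the orthogonal projector onto the orthogonal complement of $G_{j-1}$ in $G_j$. It factors through a rational homomorphism $\beta_j:A_j\to A$, and $\sum\beta_j$ maps $\fb$ isomorphically onto $\Lie A$. Put $\Delta_A=\sum p_j/n_j$. Then $\Delta_Ax=\sum\beta_j(z_j)/n_j$ has bounded height.

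Let $\tilde\Phi\in\End(A)_\Q$ be the orthogonal projector with kernel $\Delta_A(\Lie H)$. It is bounded, and its limit $\Phi\in\End(A)_\R$ is a projector of rank $r$. Since $\tilde\Phi\Delta_Ax=\tilde\Phi\Delta_Ae$ has height tending to $0$, so does $\Phi\Delta_Ax$. Define a real homomorphism on $\bA$ by
\[ \Psi(v_1,\dots,v_s)=\Bigl(\Phi\bigl(\textstyle\sum_j\beta_jv_j\bigr),\ \rho_1v_1,\dots,\rho_{s-1}v_{s-1}\Bigr). \]
Then $\Psi\Delta\bz=(\Phi\Delta_Ax,\,z_2/n_1,\dots,z_s/n_{s-1})$, so $\Psi$ is null for $\bz$. We have $\dim\Psi(\fb)=r$. The last components of $\Psi$ show that $\Psi^{-1}(\Psi(\fb))=\fb$. Hence, for every subspace $T\subset\Lie\bA$,
\begin{equation}\label{count}
\Psi(\fb)\subset\Psi(T)\quad\Longrightarrow\quad\Psi(T\cap\fb)=\Psi(\fb)\ \text{ and }\ \dim(T\cap\fb)\ge r .
\end{equation}

\subsection{The case of equality}

The inequality in the next proposition is contained in \cite{OAI}. What we need is the second sentence.

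\begin{prop}\label{rigid}
We have $r\le d$. If $r=d$, then $\Psi$ is immersive on $\bV=\prod V_j$, the $F$-locus of $x$ is $V$, and $A_s\ne0$.
\end{prop}

\begin{proof}
A superscript $+$ denotes omission of the last factor. Let $\Psi^+$ be the map on $\bA^+=\bA/A_s$ obtained by reducing $\Psi$ modulo $\Psi(\fb_s)$. It is null for $\bz^+$. If $s=1$, the statements about $\bA^+$ below are empty.

\emph{Step 1: if $C$ is adapted to $(\bV^+,\Psi^+)$, then $\fc\supset\fb^+$.} By Lemma \ref{adapted}, $\Psi^+_C$ is immersive on $\bV^+_C$. The scales $n_1,\dots,n_{s-1}$ tend to infinity. So Proposition \ref{high} shows that $z_j$ has height $o(n_j^2)$ modulo $C_j$. Now apply \eqref{minimal}.

\emph{Step 2: the inequality.} Let $W_j\subset V_j$ be the $F$-locus of $z_j$. Take a general point $v\in\bV$, and a member $\bW'$ through $v$ of the family in Lemma \ref{family}. Put $T=T_v\bV$ and $T'=T_v\bW'\subset T$. The variety $W_s=V_s$ generates $A_s$, so Proposition \ref{low} gives
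\begin{equation}\label{A}
\Psi(\fb_s)\subset\Psi(T').
\end{equation}
Step 1 and condition (b) give $\Psi^+(\fb^+)\subset\Psi^+(T^+)$. Together with \eqref{A}, this yields $\Psi(\fb)\subset\Psi(T)$. But
\[ \dim(T\cap\fb)=\sum_j(\dim V_j-\dim V_{j+1})=d, \]
so $r\le d$ by \eqref{count}. If $r=d$, then $\Psi$ is injective on $T\cap\fb$. It is then injective on $T$, because $\ker\Psi\subset\fb$.

\emph{Step 3: the $F$-locus.} Assume that $r=d$. Let $C$ be adapted to $(\bW^+,\Psi^+)$, and hence to every member of the family. We show that $C$ is also adapted to $(\bV^+,\Psi^+)$. Condition (b) is inherited from $T'\subset T$.

For (a), take $u\in T^+$ with $\Psi^+(u)=0$. Then $\Psi(u)\in\Psi(\fb_s)$, so $\Psi(u)\in\Psi(T')$ by \eqref{A}. Since $\Psi$ is injective on $T$, we get $u\in T'$. Condition (a) for $\bW'^+$ now gives $u\in\fc$.

Step 1 therefore applies and gives $\fc\supset\fb^+$. Condition (b) for $\bW'^+$ then yields $\Psi^+(\fb^+)\subset\Psi^+(T'^+)$. With \eqref{A} we obtain $\Psi(\fb)\subset\Psi(T')$. We have $\rho_j(W_j)=W_{j+1}$, and generic ranks are constant in the family. So \eqref{count} gives
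\[ d=r\le\dim(T'\cap\fb)=\sum_j(\dim W_j-\dim W_{j+1})=\dim W_1 . \]
Thus $W_1=V$.

\emph{Step 4: the bounded quotient.} Suppose that $r=d$ and $A_s=0$. Then $s\ge2$, and $\Psi^+=\Psi$ is immersive on $\bV^+$. Proposition \ref{high} gives $\hh(z_1)=o(n_1^2)$, contrary to the choice of $n_1$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{proofmain}

We apply the above to $x=(x_i)$ and $H=(H_i)$, along an arbitrary ultrafilter. Fix proper closed subsets $Z_1\subset Z_2\subset\cdots$ of $V$ such that every proper closed subset over $\Qb$ lies in one of them.

\medskip\noindent\emph{Parts (1) and (4).} A component of a closed set of bounded degree defined over $K$ is defined over $F$. So (1) follows because the $F$-locus of $x$ is $V$. For (4), take the quotient $A\to A_s$.

\medskip\noindent\emph{Part (2).} Let $\omega$ be the pull-back to $A$ of a non-zero invariant $d$-form on $A/H$, defined over $K$. It is a point of $\bigwedge^d(\Lie A)^\vee$ over $F$. If $\omega$ does not vanish identically on $V$, its zeros and the singular points of $V$ form a proper closed subset over $F$. The point $x$ avoids this subset, which is the assertion.

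Suppose instead that $\omega$ vanishes on $V$. Then $V\to A/H$ is not generically finite, so $V\cap(x_i+H_i)$ contains a curve through $x_i$. Choose $l(i)\to\infty$ with $x_i\notin Z_{l(i)}$. The curve meets $Z_{l(i)}$ in a finite set. Take a hyperplane over $K$ that avoids this set and does not contain $V$, and let $x_i'$ be a point where it meets the curve. Then $x'\in H+e$ has $\Qb$-locus $V$ but a smaller $F$-locus. This contradicts Proposition \ref{rigid}.

\medskip\noindent\emph{Part (3).} Let $j$ be the largest index $\le s$ such that $\pi$ factors through $A_j$. By \eqref{minimal}, or because $n_s=1$, we have $n_j^2=O(1+\hh(\pi x))$. We regard $\bar N$ as a bundle on $A_j$.

By (2), $V\to A/H_i$ is generically finite and surjective, so $V\cap(H_i+A_{\rm tors})$ is dense in $V$. For fixed $i$, the height $h_{\pi^*\bar N}$ tends to $h_{\pi^*\bar N}(V\cdot H_i)$ along any generic sequence in this set. This is Lemma \ref{effective} with all data fixed, applied to $\pm\bar N$. We can therefore choose
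\begin{equation}\label{compare}
x_i'\in V\cap(H_i+A_{\rm tors}),\qquad x_i'\notin Z_i,\qquad\bigl|h_{\bar N}(\pi x_i')-h_{\pi^*\bar N}(V\cdot H_i)\bigr|<1/i .
\end{equation}
Let $z_l'$ be the image of $x'$ in $A_l$. Here the $A_l$, the scale $\bn$ and the map $\Psi$ are those constructed from $x$.

We claim that $\bz'$ has scale $\bn$. If not, choose an integer $\theta\to\infty$ with $\theta^2\asymp\max_l\hh(z'_l)/n_l^2$. Then $\bz'$ has scale $\theta\bn$. The point $\Delta_Ax'/\theta$ has bounded height and is killed by $\tilde\Phi$, so $\Psi$ is null for $\bz'$ at that scale. Since $\Psi$ is immersive on $\bV$, Proposition \ref{high} gives $\hh(z_l')=o(\theta^2n_l^2)$ for all $l$. This contradicts the choice of $\theta$.

So $\bz'$ has scale $\bn$, and for the same reason as before $\Psi$ is null for it. Proposition \ref{rigid}, applied to $x$ and to $x'$, shows that $z_l$ and $z'_l$ both have $F$-locus $V_l$. Proposition \ref{formula} thus applies to $\bz$ and to $\bz'$, with the same $\bV$ and the same $\bar M$. It gives
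\[ \lim n_j^{-2}h_{\bar N}(\pi x)=I(n_j^{-2}\bar N)=\lim n_j^{-2}h_{\bar N}(\pi x'). \]
Together with \eqref{compare}, this proves (3).

\medskip\noindent\emph{Part (5).} Apply (3) to the bundles $\mathcal O(f)$ over the original field $K$, and use the density of the functions $f$. \qed

\begin{proof}[Proof of Corollary \ref{open}]
Enumerate the non-zero quotients $\pi_1,\pi_2,\dots$ of $A$. If the corollary fails, then for every $i$ there is a point $x_i\notin Z_i$ on a subgroup of codimension $d$ such that either the intersection is not transversal at $x_i$, or $\hh(\pi_lx_i)>i$ for all $l\le i$. One alternative occurs for infinitely many $i$. This contradicts part (2) or part (4) of Theorem \ref{main}.
\end{proof}

\section{Applications}\label{appl}

\subsection{Proof of Theorem \ref{XY}}

Put $g=\dim A$, $b=\dim Y$ and $V=Y\times X$. Then $V$ generates $A^2$ and has dimension $g$, which is the codimension of every graph.

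\medskip\noindent\emph{Part (1).} We first show that $x=(y,ny)$ is generic in $V$. Let $Z$ be its $\Qb$-locus along any ultrafilter, and let $G\subset A^2$ be the abelian subvariety generated by $Z-Z$. The first projection maps $Z$ onto $Y$, and hence $G$ onto $A$. So $Z\subset G+(0,P)$ for a fixed point $P$, and there is $\gamma\in\End(A)_\Q$ such that $a\mapsto(a,\gamma a)$ is a rational homomorphism into $G$.

Let $\varphi_n(a,a')=na-a'$. Since $n-\gamma$ is invertible for large $|n|$, the map $\varphi_n:G\to A$ is surjective. The identity component $H$ of its kernel therefore has codimension $g$ in $G$. We have $\varphi_n(x-(0,P))=P$. So $x-(0,P)\in H+e$, where up to torsion $e=(a,\gamma a)$ with $a=(n-\gamma)^{-1}P$. As $\hh(e)=O(n^{-2})$, Proposition \ref{rigid} applies in $G$ and gives $g\le\dim Z$. Hence $Z=V$.

Theorem \ref{main} now applies to $(x_i,\Gamma_{n_i})$. Its parts (1) and (2) give the statements on degrees and transversality. In particular $\varphi_n|_V$ is generically finite, of degree $n^{2b}(X\cdot Y)>0$.

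Put $\bar M_n=\varphi_n^*\bar L$, and let $\bar N$ be an integrable bundle pulled back from the first factor. The number $\bar M_n^g\cdot\bar N\cdot V$ is a polynomial in $n$. It is $O(n^{2b})$, because $2n^2\mathrm{pr}_1^*\bar L+2\mathrm{pr}_2^*\bar L-\bar M_n$ is nef and a product of more than $b+1$ bundles pulled back from $Y$ vanishes. Since $M_n^g\cdot V=n^{2b}(L^g)(X\cdot Y)$, the limit
\[ J(\bar N)=\lim_{|n|\to\infty}h_{\bar N}(V\cdot\Gamma_n) \]
exists. Theorem \ref{main}(3) with $\bar N=\bar L$ gives $\hh(y_i)=O(1)+o(1+\hh(y_i))$, so $\hh(y_i)$ is bounded. A second application gives
\begin{equation}\label{limit}
h_{\bar N}(y_i)\to J(\bar N)\quad\text{for every integrable }\bar N .
\end{equation}
This contains the convergence of the heights and, for $\bar N=\mathcal O(f)$, the equidistribution.

At an archimedean place, $c_1(\bar L)^g$ is $(L^g)$ times the Haar form. Pull the Haar form back under $(a,a')\mapsto a-a'$ and integrate over $a'\in X$. The result is the average of the translates of $X$, which is $\eta_X$. So the projection of $c_1(\bar M_n)^g$ to $Y$ is $(L^g)[n]^*\eta_X=n^{2b}(L^g)\eta_X$. This identifies the limit measure.

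\medskip\noindent\emph{Part (2).} Let $\lambda_i\in\End(A)$ be distinct, and let $y_i\in Y$ be non-torsion with $\lambda_iy_i\in X$. By Theorem \ref{main}(2), both assertions follow once we show that $(y_i,\lambda_iy_i)$ is generic in $V$. Let $Z$ be its $\Qb$-locus along any ultrafilter. If $Z$ generates $A^2$, then Proposition \ref{rigid} gives $g\le\dim Z$, so $Z=V$.

Otherwise, as $A$ is simple, $(\alpha+\beta\lambda)y=P$ for a fixed point $P$ and fixed endomorphisms $(\alpha,\beta)\ne(0,0)$. The map $\alpha+\beta\lambda$ is an isogeny for all but at most one $\lambda$. So $y$ and $\lambda y$ lie in the division hull of $\End(A)P$, a group of finite rank. By the Mordell--Lang theorem \cite{Mc}, this group meets each of the proper subvarieties $X$ and $Y$ in a finite set. Hence $y$ and $\lambda y$ are fixed. Then $y$ is killed by an isogeny $\lambda_i-\lambda_{i'}$, so it is torsion. This is a contradiction. \qed

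\subsection{Proof of Theorem \ref{weier}}

We may enlarge $K$ so that $\xi$ is rational. In the Jacobian $A$, both $Y=C-\xi$ and $X=\Theta$ are generating subvarieties, and $X\cdot Y=g$. A point $y$ is a Weierstrass point of order $m$ exactly when the class $D=mK_C-ry$, of degree $g-1$, is effective. Since $D-(g-1)\xi=-r(y-\xi)$, this says that $[-r](y-\xi)\in\Theta$.

There are finitely many Weierstrass points of each order, so $m_i\to\infty$. Distinct points on a curve form a generic sequence. So Theorem \ref{XY}(1) applies, and $[K(y_i):K]\to\infty$.

Suppose that the intersection is transversal at $y$. By Riemann's singularity theorem $h^0(D)=1$, and the tangent hyperplane of $\Theta$ is given by the differential with divisor $|D|+|K_C-D|$. Transversality says that this differential does not vanish at $y$. So $h^0(D-y)=0$ and $h^0(K_C-D-y)=0$, and Riemann--Roch gives $h^0(D+y)=1$. The vanishing orders of $H^0(mK_C)$ at $y$ are therefore $0,\dots,r-2,r$.

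It remains to compute $J(\bar N)$. On $A\times\Theta$, take $g$ copies of the pull-back of $\bar L$ under $(a,a')\mapsto a-a'$. Their Deligne pairing along $\Theta$ is an integrable adelic line bundle $\bar E$ on $A$ (see \cite{Z95,YZ}), and
\[ \bar M_n^g\cdot\bar N\cdot V=[n]^*\bar E\cdot\bar N\cdot Y . \]
The archimedean computation above shows that $E$ has the class of $(L^g)\Theta$. So $\bar E=(L^g)\bar\Theta+\bar E^-+\mathcal O(f)$, where $\bar\Theta$ and the antisymmetric bundle $\bar E^-$ carry canonical metrics, and $f$ is bounded and supported at finitely many places. Consequently
\[ [n]^*\bar E\cdot\bar N\cdot Y=n^2(L^g)\,\bar\Theta\cdot\bar N\cdot Y+O(|n|),\qquad\text{and so}\qquad J(\bar N)=\frac{\bar\Theta\cdot\bar N\cdot Y}{g}. \]
By \eqref{limit}, the Galois orbits equidistribute to $c_1(\bar\Theta|_Y)_v/g$, and $\hh_\Theta(y_i-\xi)\to\bar\Theta^2\cdot Y/g$. This measure is the Arakelov measure or the admissible measure, according to the place \cite{Z93}. Finally, Zhang's formula for the height of a curve in its Jacobian (\cite{Z95}; see also \cite{dJ}) reads $\bar\Theta^2\cdot Y/(2g)=\omega_a^2/(8g-8)$. \qed

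\end{document}
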